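\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\numberwithin{equation}{section}

\title[Trigonometric $R$-matrices with a generic diagonal limit]
{The classification of trigonometric $R$-matrices with a generic diagonal limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R(z)$ be a power series solution of the quantum Yang--Baxter equation with multiplicative spectral parameter, acting on the tensor square of a finite-dimensional space. Assume that $R(0)$ is diagonal and generic; positive diagonal entries suffice. We prove that, up to a diagonal twist, $R(z)$ is the $R$-matrix of a product of quantum groups of finite and affine type, multiplied by a solution with coefficients in their commutant. No symmetry algebra or classical limit is assumed. We deduce a solution of the Baxterization problem for Drinfeld--Jimbo $R$-matrices: when $q$ is not a root of unity, every non-trivial Baxterization of the $R$-matrix of a simple $U_q(\g)$-module comes from an untwisted or twisted quantum affine algebra. For transcendental $q$ we list the highest weights for which one exists. The proofs extract Chevalley generators from the homogeneous components of the Yang--Baxter equation.
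\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This article concerns the quantum Yang--Baxter equation
\begin{equation}\label{YBE}
R_{12}(z)R_{13}(zw)R_{23}(w)=R_{23}(w)R_{13}(zw)R_{12}(z).
\end{equation}
By a \emph{solution} we mean a series $R(z)\in\End(V\otimes V)[\![z]\!]$ satisfying \eqref{YBE}, where $V$ is a nonzero finite-dimensional complex vector space. It has been known since the work of Bazhanov, Drinfeld and Jimbo \cite{Baz85,Dri85,Jim86a} that representations of quantum affine algebras give solutions. For the classical Yang--Baxter equation there is a converse: Belavin and Drinfeld \cite{BD82} showed that the non-degenerate trigonometric solutions with values in a simple Lie algebra are governed by affine Dynkin diagrams. Finding a quantum converse is a long-standing problem.

Closely related is the problem that Jones \cite{Jon90} named \emph{Baxterization}: given a constant solution $R_0$, find the solutions with $R(0)=R_0$. When $R_0$ is the $R$-matrix of a $U_q(\g)$-module, the standard method is to extend the module to a quantum affine algebra \cite{ZGB91,DGZ96,GMW96}. This does not say whether other Baxterizations exist, and it says nothing about modules which do not extend. Our goal is to prove the converse for all solutions with a generic diagonal limit, and to use it to answer both questions.

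\subsection{Main results}\label{ssec:results}

We say that a solution has a \emph{generic diagonal limit} if $V$ has a basis $\{v_a\}$ such that
\begin{equation*}
R(0)(v_a\otimes v_b)=c_{ab}\,v_a\otimes v_b,\qquad c_{ab}\in\C^\times,
\end{equation*}
and the subgroup of $\C^\times$ generated by the numbers $c_{aa}$ and $c_{ab}c_{ba}$ is torsion-free. The second condition is automatic if all $c_{ab}$ are positive. The following theorem combines Lemma \ref{L:twist} and Theorem \ref{T:main}.

\begin{theoremintro}\label{T:I}
Up to a diagonal twist, every solution with a generic diagonal limit has the form
\begin{equation*}
R(z)=R^U(z)\,N(z),
\end{equation*}
where:
\begin{enumerate}
\item $U$ is a Drinfeld--Jimbo algebra acting on $V$. Its Cartan matrix is a direct sum of matrices of finite and affine type, and each summand has its own quantum parameter, which is not a root of unity.
\item $R^U(z)$ is the universal $R$-matrix of $U$ evaluated on $V\otimes V$, for a grading in which the generators $E_i$ have positive degrees.
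\item $N(z)$ is a solution lying in $1+z\,\End_U(V)^{\otimes2}[\![z]\!]$.
\end{enumerate}
The factorization is unique, and every such product is a solution.
\end{theoremintro}

The factor $N(z)$ is a scalar whenever $\End_U(V)=\C$. This happens, for instance, if the twisted solution is irreducible and has a one-dimensional weight space; see Corollary \ref{C:irred}.

Now let $\g$ be a complex simple Lie algebra, and let $q\in\C^\times$ be not a root of unity. Let $V=V(\lambda)$ be the simple type $1$ module of $U_q(\g)$ with highest weight $\lambda\neq0$, and let $R_V$ be its constant $R$-matrix. A \emph{Baxterization} of $R_V$ is a solution with $R(0)=R_V$. It is \emph{trivial} if it is a scalar series times $R_V$. We number the fundamental weights $\varpi_i$ as in Bourbaki.

\begin{theoremintro}\label{T:II}
The non-trivial Baxterizations of $R_V$ are the series $f(z)\widehat R(z^s)$, where $f(z)\in1+z\C[\![z]\!]$, $s\geq1$, and $\widehat R(z)$ is the $R$-matrix of an extension of $V$ to a quantum affine algebra whose Dynkin diagram is that of $\g$ with one node added.

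If $q$ is transcendental, a non-trivial Baxterization exists if and only if $\lambda$ appears in the following table, where $k,l\geq0$ and $i$ is any node.
\begin{equation*}
\begin{array}{l|l}
A_n&\text{all }\lambda\\
B_n\ (n\geq2)&k\varpi_1,\quad k\varpi_1+\varpi_n,\quad k\varpi_n,\quad\varpi_i\\
C_n\ (n\geq3)&k\varpi_1,\quad k\varpi_n,\quad k\varpi_n+\varpi_i\\
D_n\ (n\geq4)&k\varpi_1+l\varpi_{n-1},\quad k\varpi_1+l\varpi_n,\quad k\varpi_{n-1}+l\varpi_n,\quad\varpi_i\\
E_6&k\varpi_1+l\varpi_6\\
E_7&k\varpi_7\\
E_8&\text{none}\\
F_4&\varpi_4\\
G_2&\varpi_1
\end{array}
\end{equation*}
\end{theoremintro}

Thus, for transcendental $q$, no simple module of type $E_8$ can be non-trivially Baxterized, and the adjoint module can be exactly when $\g$ is classical. For $\g=\mathfrak{sl}_2$ the proof leaves only the fused six-vertex solution in each spin, together with the Izergin--Korepin solution in spin $1$.

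\subsection{The construction of $U$}\label{ssec:method}

The method comes from the article \cite{RW23} of Rupert and Wendlandt. They start from the known $R$-matrix of $V(\lambda)$ and split the relations $RL_1L_2=L_2L_1R$ into homogeneous components. The lowest components of $L$ are Chevalley generators, and the others are determined by induction. Relations which are invisible on $V$ are detected on its tensor powers.

We apply this analysis when $R$ itself is unknown, reading \eqref{YBE} as an $RLL$ relation with $L=R$. There is then no root system to begin with. We take as simple roots the nonzero weights of the primitive components of $L$. The Cartan matrix is of finite or affine type because the corresponding reflections permute the finitely many weights of $V$. An induction on the power of $z$ shows that these generators account for all of $R(z)$, except for a factor of weight zero.

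Several other ideas are borrowed. The paired algebras of Section \ref{sec:B} are a version of the constructions in \cite{FRT90,Rad93}. Treating primitive elements as new simple roots follows Sevenhant and Van den Bergh \cite{SV01}, whose argument uses a positive definite form that is not available here. Lemma \ref{L:radical} is a variant of the Gabber--Kac argument \cite[\S9.11]{Kac90}.

\subsection{Remarks}\label{ssec:remarks}

Let us compare these theorems with the closest results known to us. In the rational case, Drinfeld \cite{Dri85} stated a converse for solutions whose first order term is the Casimir tensor of a given simple Lie algebra. Kennedy \cite{Ken92} and Bytsko \cite{Byt06} classified regular solutions with $\mathfrak{sl}_2$ or $U_q(\mathfrak{sl}_2)$ symmetry in small spin, with no condition on the limit. Fr\o nsdal \cite{Fro97} studied universal solutions which are assumed to be series in given generators. For constant solutions, Ufer \cite{Ufe07} related triangular braidings to pointed Hopf algebras, and quantum groups are characterized among pointed Hopf algebras by growth conditions in \cite{Ros98,AS04}. Work on $R$-matrix presentations and explicit intertwiners, such as \cite{JLM20,RW23,DM26}, starts from a given algebra. In Theorem \ref{T:I} neither the algebra nor its generators are given, and $\dim V$ is arbitrary.

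The new content of Theorem \ref{T:II} is that there are no other Baxterizations. Its first part reduces the problem to representation theory. The table is then derived from published results on quantum affine algebras, which we state where they are used.

We also record the limits of these results. Genericity cannot be dropped: the solutions attached to superalgebras and to roots of unity have non-generic diagonal limits. Elliptic solutions are not power series in $z$ and are not considered. We do not classify the factors $N(z)$ when $\End_U(V)\neq\C$. Finally, the table is proved only for transcendental $q$.

\subsection{Outline}

Section \ref{sec:prelim} fixes our conventions on quantum groups. In Section \ref{sec:B} we attach two graded algebras to a solution and find Chevalley generators in them. Theorem \ref{T:I} is proved in Section \ref{sec:main}, and Theorem \ref{T:II} in Section \ref{sec:Bax}.

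\section{Preliminaries on quantum groups}\label{sec:prelim}

\subsection{Weighted spaces}\label{ssec:weighted}

Let $\Gamma$ be a uniquely divisible subgroup of $\C^\times$. Every finitely generated torsion-free subgroup of $\C^\times$ lies in such a group: if $e^{t_1},\dots,e^{t_k}$ is a basis, take $\Gamma=\exp(\sum_j\Q t_j)$.

\begin{definition}
A \emph{weighted space} consists of a lattice $\Lambda$, a non-degenerate symmetric bicharacter $\chi:\Lambda\times\Lambda\to\Gamma$, and a finite-dimensional graded space $V=\bigoplus_{\mu\in\Lambda}V_\mu$ whose weights generate $\Lambda$.
\end{definition}

If $W$ and $W'$ are $\Lambda$-graded, we let $K_\beta$ act on $W_\mu$ by $\chi(\beta,\mu)$, and we let $D$ act on $W_\mu\otimes W'_\nu$ by $\chi(\mu,\nu)$. For an operator $x$ of weight $\beta$ one has
\begin{equation}\label{D-conj}
D^{-1}(x\otimes1)D=x\otimes K_\beta^{-1},\qquad D^{-1}(1\otimes x)D=K_\beta^{-1}\otimes x .
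\end{equation}

Suppose that $V$ is graded by an abelian group and that a solution $R(z)$ preserves the total weight. Let $\psi$ be a bicharacter of this group, and let $\Psi$ act on $V_\mu\otimes V_\nu$ by $\psi(\mu,\nu)$. Then $\Psi_{21}^{-1}R(z)\Psi$ is again a solution \cite{Res90}. We call it a \emph{diagonal twist} of $R(z)$.

\begin{lemma}\label{L:twist}
Let $R(z)$ have a generic diagonal limit. Then $V$ has the structure of a weighted space for which some diagonal twist of $R(z)$ preserves the total weight and has constant term $D$.
\end{lemma}

\begin{proof}
Let $\chi'$ be the bicharacter of $\bigoplus_a\Z\epsilon_a$ with $\chi'(\epsilon_a,\epsilon_b)=c_{ab}$. Let $\Lambda'$ be the quotient of this group by the intersection of the left and right kernels of $\chi'$, and give $v_a$ the weight $\epsilon_a\in\Lambda'$. Setting $w=0$, and then $z=0$, in \eqref{YBE} shows that $R(z)$ preserves the total $\Lambda'$-weight.

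Choose $\Gamma$ containing all $c_{aa}$ and $c_{ab}c_{ba}$. Let $\chi(\mu,\nu)$ be the square root in $\Gamma$ of $\chi'(\mu,\nu)\chi'(\nu,\mu)$. Since $\chi'(\mu,\mu)\in\Gamma$, the bicharacter $\chi'/\chi$ is alternating. Its triangular part with respect to a cyclic decomposition of $\Lambda'$ gives a bicharacter $\psi$ with
\[
\psi(\nu,\mu)/\psi(\mu,\nu)=\chi'(\mu,\nu)/\chi(\mu,\nu).
\]
The twist by $\psi$ has constant term $\chi(\mu,\nu)$ on $V_\mu\otimes V_\nu$. Take $\Lambda$ to be the quotient of $\Lambda'$ by the kernel of $\chi$. It is a lattice because $\Gamma$ is torsion-free.
\end{proof}

The same specializations show that any solution on a weighted space with $R(0)=D$ preserves the total weight.

\subsection{The Hopf algebra $U$}\label{ssec:U}

We will use the following fact repeatedly.

\begin{lemma}\label{L:sl2}
Let $W$ be a finite-dimensional type $1$ module of $U_p(\mathfrak{sl}_2)$, where $p$ is not a root of unity. Let $X\in\End(W)$ be a nonzero operator of weight $m\in\Z$ which commutes with $F$. Then $m\leq0$, and if $m=0$ then $X$ commutes with $E$. The same holds with $E$ and $F$ exchanged and $m$ replaced by $-m$.
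\end{lemma}

\begin{proof}
The module $W$ is generated under $F$ by highest weight vectors. If $v$ is one, of weight $l$, then $F^{l+1}Xv=0$. For $m>0$ the operator $F^{l+1}$ is injective in weight $l+m$, which forces $X=0$. For $m=0$ its kernel in weight $l$ consists of highest weight vectors, so $X$ is a module map.
\end{proof}

\begin{definition}\label{D:datum}
A \emph{Drinfeld--Jimbo datum} on a weighted space $V$ consists of:
\begin{enumerate}
\item a generalized Cartan matrix $A=(a_{ij})_{i,j\in I}$, with $I$ finite and possibly empty, whose indecomposable blocks are of finite or affine type;
\item elements $\alpha_i\in\Lambda$, $q_i\in\Gamma\setminus\{1\}$ and $s_i\in\Z_{>0}$ such that $\chi(\alpha_i,\alpha_j)=q_i^{a_{ij}}$;
\item operators $E_i,F_i\in\End(V)$ of weights $\alpha_i,-\alpha_i$ such that
\begin{equation}\label{EF}
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\qquad\text{where }K_i=K_{\alpha_i}.
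\end{equation}
\end{enumerate}
\end{definition}

The $\alpha_i$ are nonzero and pairwise distinct. Since $K_i^2\neq1$ on $V$, the operators $E_i$ and $F_i$ are nonzero. On each block of $A$ we have $q_i=p^{d_i}$ for some $p\in\Gamma\setminus\{1\}$, where the $d_i>0$ are symmetrizing integers.

Let $\widetilde U$ be the algebra generated by the group $\{K_\beta\}_{\beta\in\Lambda}$ and elements $E_i,F_i$ of weights $\pm\alpha_i$, subject to \eqref{EF}. It is a Hopf algebra in which the $K_\beta$ are grouplike and
\begin{equation*}
\Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\qquad\Delta(F_i)=F_i\otimes1+K_i^{-1}\otimes F_i .
\end{equation*}
Let $J^+$ and $J^-$ be the radicals of the standard pairing between the free algebras on the $E_i$ and on the $F_i$ \cite[Ch.~1]{Lus93}. We define $U$ to be the quotient of $\widetilde U$ by the ideal generated by $J^\pm$. This ideal contains the $q$-Serre relations.

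By a \emph{weight module} we mean a finite-dimensional $\Lambda$-graded module on which $K_\beta$ acts as in Section \ref{ssec:weighted}. It is of type $1$ for each $U_{q_i}(\mathfrak{sl}_2)$, since $-1\notin\Gamma$. The next lemma shows that $\widetilde U$, $U$ and the algebra defined by the $q$-Serre relations all have the same weight modules.

\begin{lemma}\label{L:radical}
The radicals $J^\pm$ act by zero on every weight module $W$ of $\widetilde U$.
\end{lemma}

\begin{proof}
We treat $J=J^+$. If $a_{ij}=0$, then $E_i$ and $E_j$ commute on $W$ by Lemma \ref{L:sl2}. Modulo these commutators the pairing is the product of the pairings of the blocks, so we may assume that $A$ is indecomposable. Grade the free algebra $T$ on the $E_i$ by $\Z^I$, and give $\Z^I$ the symmetric form with matrix $(d_ia_{ij})$.

We induct on the height of $\gamma=(n_i)\in\Z_{\geq0}^I$. Let $J'$ be the ideal generated by the components of $J$ of smaller height, and let $x\in J_\gamma\setminus J'$. The algebra $T$ is a braided Hopf algebra, $J'$ is a Hopf ideal, and $x$ is a nonzero primitive element of $T/J'$. Hence the square of the antipode fixes $x$. On any monomial of degree $\gamma$ this square is multiplication by $p^{(\gamma,\gamma)-2\sum_in_id_i}$. Therefore $(\gamma,\gamma)>0$, and $x$ has positive weight for some $U_{q_i}(\mathfrak{sl}_2)$.

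The commutator $[x,F_i]$ is a combination of skew derivatives of $x$, multiplied by $K_i^{\pm1}$. These derivatives lie in $J'$. So $x$ commutes with $F_i$ on $W$, and it acts by zero by Lemma \ref{L:sl2}.
\end{proof}

\subsection{$R$-matrices}\label{ssec:R}

For $\gamma=(n_i)\in\Z_{\geq0}^I$, let $\Theta^U_\gamma\in U^+_\gamma\otimes U^-_{-\gamma}$ be the canonical tensor of the pairing, which is non-degenerate by the definition of $U$. It is $1$ for $\gamma=0$, and it is $(q_i-q_i^{-1})E_i\otimes F_i$ for the $i$-th basis vector. Set
\begin{equation*}
\Theta^U(z)=\sum_\gamma z^{\sum_in_is_i}\,\Theta^U_\gamma,\qquad R^U(z)=D\,\Theta^U(z).
\end{equation*}
On weight modules, $R=R^U$ satisfies \eqref{YBE} and
\begin{equation}\label{hex}
(\Delta\otimes\Id)R(z)=R_{13}(z)R_{23}(z),\qquad(\Id\otimes\Delta)R(z)=R_{13}(z)R_{12}(z).
\end{equation}
Moreover, $\Theta=\Theta^U$ satisfies
\begin{align}
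\Theta(z)\,(z^sE\otimes K_\beta+1\otimes E)&=(z^sE\otimes K_\beta^{-1}+1\otimes E)\,\Theta(z),\label{intE}\\
\Theta(z)\,(F\otimes1+z^sK_\beta^{-1}\otimes F)&=(F\otimes1+z^sK_\beta\otimes F)\,\Theta(z)\label{intF}
\end{align}
for $(E,F,s,\beta)=(E_i,F_i,s_i,\alpha_i)$. These are the standard properties of the $R$-matrix of a quantum double. See \cite[\S4.1--4.2]{Lus93}, where the proofs need only the non-degeneracy of the pairing, and \cite[\S2.4]{RW23} for the present conventions.

\section{The algebras $B^+$ and $B^-$}\label{sec:B}

Throughout this section, $V$ is a weighted space and $R(z)$ is a solution with $R(0)=D$.

\subsection{Definition and first properties}\label{ssec:B-def}

A \emph{word} is a space $W=V(u_1)\otimes\cdots\otimes V(u_m)$ with $m\geq1$, where $V(u)$ is a copy of $V$ labelled by $u\in\C^\times$. We write $W(t)$ for the word obtained by multiplying all labels by $t$. Set
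\[
\cA=\prod_W\End(W),\qquad\cA^{(2)}=\prod_{W,W'}\End(W\otimes W')\supset\cA\otimes\cA .
\]
For $x\in\cA$, let $\Delta(x)\in\cA^{(2)}$ be the family $(x_{W\otimes W'})$.

Define $R(z)$ on $V(u)\otimes V(u')$ to be $R(zu/u')$, and extend it to all pairs of words by \eqref{hex}. This gives an element of $\cA^{(2)}[\![z]\!]$ with constant term $D$. It preserves the total weight and, by induction on the lengths, it satisfies \eqref{YBE} on every triple of words. Write
\[
\Theta(z)=D^{-1}R(z)=\sum_{n\geq0}\Theta_nz^n,\qquad\Theta_n=\sum_{\beta\in\Lambda}\Theta_{n,\beta},
\]
where $\Theta_{n,\beta}$ has weight $\beta$ in the first factor and $-\beta$ in the second. By \eqref{D-conj}, the relations \eqref{hex} become
\begin{align}
(\Delta\otimes\Id)\Theta_n&=\sum_{m,\beta}(\Theta_{m,\beta})_{13}\,(K_\beta)_2\,(\Theta_{n-m})_{23},\label{hex1}\\
(\Id\otimes\Delta)\Theta_n&=\sum_{m,\beta}(\Theta_{m,\beta})_{13}\,(K_\beta^{-1})_2\,(\Theta_{n-m})_{12}.\label{hex2}
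\end{align}

\begin{definition}
Let $B^+_{n,\beta}$ and $B^-_{n,\beta}$ be the subspaces of $\cA$ spanned by the elements $(\Id\otimes\varphi)\Theta_{n,\beta}$ and $(\varphi\otimes\Id)\Theta_{n,\beta}$, respectively, for all words $W$ and all $\varphi\in\End(W)^*$. Set $B_n^\pm=\sum_\beta B^\pm_{n,\beta}$ and $B^\pm=\sum_nB_n^\pm$.
\end{definition}

An element $x\in B^\pm_{n,\beta}$ has weight $\pm\beta$ and satisfies $x_{W(t)}=t^{\pm n}x_W$. So these sums are direct. Note that $B_0^\pm=\C$.

\begin{lemma}\label{L:B}
The spaces $B^\pm$ are bigraded subalgebras of $\cA$, and each $B_n^\pm$ is finite-dimensional. The element $\Theta_{n,\beta}$ lies in $B^+_{n,\beta}\otimes B^-_{n,\beta}$, and it is the canonical tensor of a perfect pairing between these spaces.
\end{lemma}

\begin{proof}
Let $\varphi'$ and $\varphi''$ be functionals attached to words $W'$ and $W''$, with $\varphi''$ supported in weight $-\beta$. Put $x'_m=(\Id\otimes\varphi')\Theta_m$ and $x''_m=(\Id\otimes\varphi'')\Theta_m$. Applying $\varphi'(K_\beta\,\cdot\,)$ and $\varphi''$ to the second and third factors of \eqref{hex2} gives
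\[
\sum_mx''_mx'_{n-m}\in B_n^+ .
\]
Replacing $W''$ by $W''(t)$ multiplies the $m$-th term by $t^{-m}$. Hence each term lies in $B_n^+$, and $B^+$ is a subalgebra.

The same formula shows, by induction on the length of a word, that $B^+$ is generated by the elements coming from words of length one. In each degree these span a space of dimension at most $(\dim V)^2$. So $B_n^+$ is finite-dimensional. The argument for $B^-$ uses \eqref{hex1}.

Choose a basis $\{x_k\}$ of $B^+_{n,\beta}$. Then $\Theta_{n,\beta}=\sum_kx_k\otimes y_k$ for unique $y_k\in\cA$. The $y_k$ are linearly independent, since otherwise the elements $(\Id\otimes\varphi)\Theta_{n,\beta}$ would span a smaller space. They span $B^-_{n,\beta}$ because the $x_k$ are linearly independent.
\end{proof}

We write $\langle\,,\rangle:B^+\times B^-\to\C$ for the resulting pairing, with distinct bidegrees orthogonal. From now on $\{x_k\}$ and $\{y_k\}$ are dual homogeneous bases of $B^+$ and $B^-$, with bidegrees $(n_k,\beta_k)$. For $x\in B^+$ and $y\in B^-$, the relations \eqref{hex1} and \eqref{hex2} give
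\begin{equation}\label{coprod}
\Delta(x)=\sum_{k,l}\langle x,y_ky_l\rangle\,x_k\otimes K_{\beta_k}x_l,\qquad
\Delta(y)=\sum_{k,l}\langle x_kx_l,y\rangle\,K_{\beta_k}^{-1}y_l\otimes y_k .
\end{equation}

\subsection{Primitive elements}\label{ssec:prim}

For $n>0$, define
\begin{align*}
P^+_{n,\beta}&=\{x\in B^+_{n,\beta}:\Delta(x)=x\otimes K_\beta+1\otimes x\},\\
P^-_{n,\beta}&=\{y\in B^-_{n,\beta}:\Delta(y)=y\otimes1+K_\beta^{-1}\otimes y\}.
\end{align*}
Call an element of $B^\pm$ \emph{decomposable} if it lies in $\sum_{m,m'>0}B_m^\pm B_{m'}^\pm$. The tensors appearing in each sum in \eqref{coprod} are linearly independent. Hence $P^\pm_{n,\beta}$ is orthogonal to all decomposable elements of $B^\mp$.

\begin{proposition}\label{P:prim}
The series $\Theta(z)$ satisfies \eqref{intE} for all $E\in P^+_{s,\beta}$, and \eqref{intF} for all $F\in P^-_{s,\beta}$. Moreover, for $E\in P^+_{s,\beta}$ and $F\in P^-_{n,\beta'}$ one has
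\begin{equation}\label{comm}
[E,F]=\langle E,F\rangle\,(K_\beta-K_\beta^{-1}).
\end{equation}
\end{proposition}

\begin{proof}
Move the three factors $D$ to the left on both sides of \eqref{YBE}. By weight conservation and \eqref{D-conj}, the result is
\begin{equation*}
\Theta_{12}(z)\,X^+\,\Theta_{23}(w)=\Theta_{23}(w)\,X^-\,\Theta_{12}(z),\qquad
X^\pm=\sum_k(zw)^{n_k}\,x_k\otimes K_{\beta_k}^{\pm1}\otimes y_k .
\end{equation*}
Take the coefficient of $w^s$ and pair the third factor with $E\in P^+_{s,\beta}$. Since $E$ is orthogonal to decomposable elements, only two terms survive on each side, and we obtain \eqref{intE}. Taking the coefficient of $z^s$ and pairing the first factor with an element of $P^-_{s,\beta}$ gives \eqref{intF}.

The coefficient of $z^n$ in \eqref{intE} is
\[
[1\otimes E,\Theta_n]=\Theta_{n-s}(E\otimes K_\beta)-(E\otimes K_\beta^{-1})\Theta_{n-s}.
\]
Pair the first factor with $F\in P^-_{n,\beta'}$. The left side gives $[E,F]$. The right side is zero if $n<s$, and its first factors are decomposable if $n>s$. For $n=s$ it gives $\langle E,F\rangle(K_\beta-K_\beta^{-1})$.
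\end{proof}

\subsection{The Cartan matrix}\label{ssec:Cartan}

We do not yet know that the pairing between $P^+_{n,\beta}$ and $P^-_{n,\beta}$ is perfect. For each $n>0$ and $\beta\neq0$, choose elements of these two spaces which descend to dual bases modulo the left and right kernels of that pairing. Denote all the chosen pairs by $(E_i,F_i)_{i\in I}$, and let $(s_i,\alpha_i)$ be their bidegrees.

\begin{proposition}\label{P:Cartan}
After rescaling the $F_i$, the action of these elements on $V=V(1)$ defines a Drinfeld--Jimbo datum, and $\langle E_i,F_i\rangle=(q_i-q_i^{-1})^{-1}$. The elements $E_i,F_i,K_\beta$ define a homomorphism $U\to\cA$ compatible with $\Delta$.
\end{proposition}

\begin{proof}
By \eqref{comm} we have $[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1})$. Since $\alpha_i\neq0$, $\chi$ is non-degenerate and $\Gamma$ is torsion-free, $K_i^2\neq1$ on $V$. In particular $E_i$ and $F_i$ are nonzero on $V$.

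Suppose that $\chi(\alpha_i,\alpha_i)=1$. Then $E_i$ and $F_i$ preserve each eigenspace of $K_i$ in $V$. Taking the trace of their commutator on these spaces gives $K_i^2=1$, a contradiction. Hence $\chi(\alpha_i,\alpha_i)=q_i^2$ for a unique $q_i\in\Gamma\setminus\{1\}$. Divide $F_i$ by $q_i-q_i^{-1}$, so that \eqref{EF} holds in $\cA$.

Now $V$ is a $U_{q_i}(\mathfrak{sl}_2)$-module, of type $1$ because $-1\notin\Gamma$. So there is $\alpha_i^\vee\in\Hom(\Lambda,\Z)$ with $\chi(\alpha_i,\mu)=q_i^{\alpha_i^\vee(\mu)}$. Set $a_{ij}=\alpha_i^\vee(\alpha_j)$. For $j\neq i$ the operator $E_j$ commutes with $F_i$, so $a_{ij}\leq0$ by Lemma \ref{L:sl2}. By the symmetry of $\chi$, we have $a_{ij}=0$ if and only if $a_{ji}=0$. The $\alpha_i$ are therefore distinct differences of weights of $V$. Thus $I$ is finite and $A$ is a generalized Cartan matrix.

The reflections $\mu\mapsto\mu-\alpha_i^\vee(\mu)\alpha_i$ permute the weights of $V$, which generate $\Lambda$. So they generate a finite group, and this group preserves a Euclidean inner product $(\,|\,)$ on $\Lambda\otimes\mathbb R$. It follows that
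\begin{equation}\label{Euclid}
\alpha_i^\vee(\mu)=2(\alpha_i|\mu)/(\alpha_i|\alpha_i).
\end{equation}
Thus $A$ has a positive semidefinite symmetrization. By \cite[Thm.~4.3]{Kac90}, its blocks are of finite or affine type.

The last assertion follows from Lemma \ref{L:radical}, applied to each word, and from the definition of $P^\pm_{n,\beta}$.
\end{proof}

\section{Identifying $R(z)$ and $R^U(z)$}\label{sec:main}

\subsection{The factorization}\label{ssec:fact}

Together with Lemma \ref{L:twist}, the next result proves Theorem \ref{T:I}.

\begin{theorem}\label{T:main}
Let $V$ be a weighted space. The solutions with $R(0)=D$ are exactly the products $R^U(z)N(z)$, where $U$ comes from a Drinfeld--Jimbo datum on $V$ and $N(z)$ is a solution in $1+z\,\End_U(V)^{\otimes2}[\![z]\!]$.

The solution determines $N(z)$. It determines the datum up to relabelling $I$ and replacing $(E_i,F_i)$ by $(t_iE_i,t_i^{-1}F_i)$ with $t_i\in\C^\times$.
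\end{theorem}

\begin{proof}
Suppose first that $N(z)\in1+z\,\End_U(V)^{\otimes2}[\![z]\!]$. Then every $N_{ab}$ commutes with every $R^U_{cd}$ on $V^{\otimes3}$. Since $R^U$ is an invertible solution, $R^UN$ is a solution if and only if $N$ is.

Now let $R(z)$ be a solution with $R(0)=D$, and take the datum of Proposition \ref{P:Cartan}. Working on all words, define
\[
N(z)=R^U(z)^{-1}R(z)=\Theta^U(z)^{-1}\Theta(z)=\sum_{n\geq0}N_nz^n .
\]
Then $N_0=1$ and $N_n=\sum_\beta N_{n,\beta}$ with $N_{n,\beta}\in B^+_{n,\beta}\otimes B^-_{n,\beta}$. Let $C$ be the centralizer of the image of $U$ in $\cA$. Its elements have weight zero. We prove that $N_n\in C\otimes C$ by induction on $n$. So let $n>0$, and assume this for all $m<n$.

\medskip\noindent\textit{Claim}. If $\beta\neq0$, then $N_{n,\beta}=0$.

\smallskip\noindent\textit{Proof of claim}. Both $R$ and $R^U$ satisfy \eqref{hex}. Hence
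\[
(\Delta\otimes\Id)N=(R^U_{23})^{-1}N_{13}R^U_{23}\,N_{23},\qquad
(\Id\otimes\Delta)N=(R^U_{12})^{-1}N_{13}R^U_{12}\,N_{12}.
\]
For $m<n$ the element $(N_m)_{13}$ commutes with $R^U_{23}$. So the coefficient of $z^n$ in the first identity is
\[
(\Delta\otimes\Id)N_n=D_{23}^{-1}(N_n)_{13}D_{23}+(N_n)_{23}+\sum_{0<m<n}(N_m)_{13}(N_{n-m})_{23}.
\]
The last sum has weight zero in the third factor. Taking the component of weight $-\beta$ there gives
\[
(\Delta\otimes\Id)N_{n,\beta}=(N_{n,\beta})_{13}(K_\beta)_2+(N_{n,\beta})_{23}.
\]
The second identity similarly gives
\[
(\Id\otimes\Delta)N_{n,\beta}=(N_{n,\beta})_{13}(K_\beta^{-1})_2+(N_{n,\beta})_{12}.
\]
Thus $N_{n,\beta}\in P^+_{n,\beta}\otimes P^-_{n,\beta}$. Consider the element
\[
\Xi=N_{n,\beta}+\sum_{(s_i,\alpha_i)=(n,\beta)}(q_i-q_i^{-1})E_i\otimes F_i\ \in\ P^+_{n,\beta}\otimes P^-_{n,\beta}.
\]
Since $\Theta=\Theta^UN$, the difference $\Theta_{n,\beta}-\Xi$ is a sum of tensors whose two factors are both decomposable. For $x\in P^+_{n,\beta}$ and $y\in P^-_{n,\beta}$ it follows that
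\[
(\Id\otimes\langle x,\cdot\,\rangle)\,\Xi=x,\qquad(\langle\,\cdot\,,y\rangle\otimes\Id)\,\Xi=y .
\]
So the pairing between $P^+_{n,\beta}$ and $P^-_{n,\beta}$ is perfect, and $\Xi$ is its canonical tensor. By the choice made in Section \ref{ssec:Cartan}, this canonical tensor is the sum over $i$ in the definition of $\Xi$. This proves the claim.

\medskip
Both $\Theta$ and $\Theta^U$ satisfy \eqref{intE} and \eqref{intF}. Hence $N(z)$ commutes with
\begin{equation}\label{Deltaz}
z^{s_i}E_i\otimes K_i+1\otimes E_i\qquad\text{and}\qquad F_i\otimes1+z^{s_i}K_i^{-1}\otimes F_i .
\end{equation}
Taking the coefficient of $z^n$ and using the inductive hypothesis, we see that $N_n$ commutes with $1\otimes E_i$ and $F_i\otimes1$. By the claim, both tensor factors of $N_n$ have weight zero. Lemma \ref{L:sl2}, applied to each word, now gives $N_n\in C\otimes C$. This completes the induction. Restricting to $V(1)\otimes V(1)$ gives the required factorization.

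For uniqueness, suppose that the nodes with $s_i<n$ and the coefficients $N_m$ with $m<n$ are known. The coefficient of $z^n$ in $R(z)$ then determines the operator
\[
N_n+\sum_{s_i=n}(q_i-q_i^{-1})E_i\otimes F_i
\]
on $V\otimes V$. Its summands are separated by weight, because the $\alpha_i$ are distinct and nonzero.
\end{proof}

\subsection{Irreducible solutions}\label{ssec:irred}

Call a solution \emph{irreducible} if $V$ has no proper nonzero subspace $V'$ such that the coefficients of $R(z)$ preserve both $V'\otimes V$ and $V\otimes V'$.

\begin{corollary}\label{C:irred}
In Theorem \ref{T:main}, suppose that $R(z)$ is irreducible and that $\dim V_\mu=1$ for some $\mu$. Then $V$ is a simple $U$-module and $N(z)$ is a scalar. If all blocks of $A$ are affine, then $R(z)$ is a scalar series times a rational function.
\end{corollary}

\begin{proof}
The subspace $UV_\mu$ is stable under both $U$ and $\End_U(V)$, so it equals $V$. Hence $\End_U(V)=\C$ and $N(z)$ is a scalar. Any $U$-submodule is then an invariant subspace for $R(z)$, so $V$ is simple.

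Suppose that all blocks are affine. Let $X$ be a nonzero weight-preserving Laurent series in $\End(V\otimes V)$ which commutes with \eqref{Deltaz}. Its leading coefficient commutes with all $F_i\otimes1$ and $1\otimes E_i$. If it has a component of weight $(\beta,-\beta)$, then $\alpha_i^\vee(\beta)\leq0$ for all $i$ by Lemma \ref{L:sl2}. By \eqref{Euclid}, the $\alpha_i^\vee$ in an affine block satisfy a linear relation with positive coefficients. So $\beta$ is orthogonal to all $\alpha_i$. It lies in their span because $V$ is simple, and thus $\beta=0$. By Lemma \ref{L:sl2} again, the leading coefficient is a scalar.

Applying this to the traceless part of $X$ shows that $X$ is a scalar. So the weight-preserving solutions of \eqref{intE} and \eqref{intF} form a line over $\C(\!(z)\!)$. These linear equations are defined over $\C(z)$.
\end{proof}

\section{Baxterizations of Drinfeld--Jimbo $R$-matrices}\label{sec:Bax}

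Let $\g$, $q$ and $V=V(\lambda)$ be as in Theorem \ref{T:II}. Let $I_\g$ be the set of nodes of $\g$, let $\theta$ be the highest root, and write $\lambda=\sum_i\lambda_i\varpi_i$. We normalize the invariant form so that short roots have square length $2$.

Fix a logarithm of $q$ and set $\Gamma=q^\Q$. Then $V$ is a weighted space, where $\Lambda$ is generated by its weights and $\chi(\mu,\nu)=q^{(\mu,\nu)}$. We have $R_V=D\,\Theta^\g$, where $\Theta^\g$ is the quasi $R$-matrix of $U_q(\g)$ acting on $V\otimes V$.

\subsection{The affine node}\label{ssec:node}

By an \emph{affine extension} of $V$ we mean a pair of operators $E_0,F_0$ of weights $\pm\alpha_0$ which, together with the generators of $U_q(\g)$, satisfy \eqref{EF} for an affine Cartan matrix indexed by $I_\g\sqcup\{0\}$. By Lemma \ref{L:radical}, it makes $V$ a module over the corresponding quantum affine algebra. Its $R$-matrix is
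\[
\widehat R(z)=D\sum_{\gamma=(n_i)}z^{n_0}\,\Theta^U_\gamma ,
\]
each coefficient being a finite sum on $V\otimes V$.

\begin{proposition}\label{P:Bax}
The non-trivial Baxterizations of $R_V$ are the series $f(z)\widehat R(z^s)$, where $f(z)\in1+z\C[\![z]\!]$, $s\geq1$, and $\widehat R(z)$ comes from an affine extension of $V$.
\end{proposition}

\begin{proof}
Let $R(z)$ be a Baxterization. Set $w=0$ in \eqref{YBE} and take the component of weight zero in the third factor. Since $R_V$ is triangular, this shows that $R_{12}(z)$ commutes with $D_{13}D_{23}$. So $R(z)$ preserves the total weight.

Let $h:\Lambda\to\Z$ be the sum of the positive coroots, so that $h(\alpha_i)=2$ for $i\in I_\g$. Let $H$ act on $V_\mu$ by $h(\mu)$. Choose an integer $M$ greater than $2+h(\mu-\nu)$ for all weights $\mu,\nu$ of $V$, and set
\begin{equation}\label{gauge}
\widetilde R(z)=(z^H\otimes1)\,R(z^M)\,(z^{-H}\otimes1).
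\end{equation}
Conjugation by $(zw)^H\otimes w^H\otimes1$ shows that \eqref{YBE} for $\widetilde R$ is equivalent to \eqref{YBE} for $R$. Moreover,
\[
D^{-1}\widetilde R(z)=1+z^2\sum_{i\in I_\g}(q_i-q_i^{-1})E_i\otimes F_i+O(z^3).
\]
Apply Theorem \ref{T:main} to write $\widetilde R=R^UN$. Comparing the coefficients of $z$ and $z^2$ shows that the nodes with $s_i\leq2$ are those of $\g$, with the same generators up to rescaling. Since $V$ is simple over $U_q(\g)$, the series $N(z)$ is a scalar.

The simple roots of $\g$ span $\Lambda\otimes\mathbb R$. So $A$ is indecomposable and has rank $|I_\g|$. Therefore either $I=I_\g$, or $A$ is affine and $I=I_\g\sqcup\{0\}$.

It remains to undo \eqref{gauge}. Put $\Theta^\g(z)=(z^H\otimes1)\Theta^\g(z^{-H}\otimes1)$ and
\[
X(z)=\Theta^\g(z)^{-1}D^{-1}\widetilde R(z)=\Theta^\g(z)^{-1}\Theta^U(z)N(z).
\]
By \eqref{gauge}, a term of $X(z)-1$ of weight $(\beta,-\beta)$ has degree in $h(\beta)+M\Z_{>0}$. If $I=I_\g$, then $X=N$ is a scalar series in $z^M$, and $R(z)$ is trivial. Otherwise
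\[
X(z)=\big(1+(q_0-q_0^{-1})z^{s_0}E_0\otimes F_0+O(z^{s_0+1})\big)N(z),
\]
so $s_0=h(\alpha_0)+Ms$ for some $s\geq1$. Then $R^U(z)$ is the transform of $\widehat R(z^s)$ under \eqref{gauge}. It follows that $N(z)=f(z^M)$ and $R(z)=f(z)\widehat R(z^s)$.

Conversely, the transform of $f(z)\widehat R(z^s)$ is a solution by Theorem \ref{T:main}. This Baxterization is non-trivial because the corresponding $X(z)$ is not a scalar.
\end{proof}

Since $V$ is simple, $\alpha_0$ lies in the root lattice of $\g$. So the node $0$ has coefficient $1$ in the primitive imaginary root. If $A$ is untwisted, it is therefore the untwisted affine matrix of $\g$, and $\alpha_0=-\theta$.

From now on $q$ is transcendental. The existence of an affine extension of a given type amounts to the solvability of finitely many polynomial equations over $\Q(q)$. We may therefore decide it over any algebraically closed field containing $\Q(q)$.

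\subsection{Untwisted extensions}\label{ssec:untwisted}

We use the following results on a finite-dimensional simple type $1$ module $L$ of the untwisted quantum affine algebra, with highest weight $\lambda$.

\begin{enumerate}
\item[(a)] If $\lambda=\varpi_{i_1}+\cdots+\varpi_{i_m}$, then $L$ embeds in a tensor product, in a suitable order, of fundamental modules with these highest weights \cite{Cha02,Kas02}.

\item[(b)] For a connected subdiagram $J$, let $L_J$ be the sum of the weight spaces of $L$ with weights in $\lambda-\sum_{j\in J}\Z_{\geq0}\alpha_j$. It is the simple module of the quantum affine algebra of $\g_J$ with the restricted Drinfeld polynomials. If $J=\{i\}$, it is simple over $U_q(\g_J)$ if and only if the roots of the $i$-th polynomial form a single $q_i$-string. Suppose that $\g$ is simply laced, that $J$ is a path of length $d\geq1$, and that the support of $\lambda$ meets $J$ exactly in its endpoints $i,j$. Then $L_J$ is simple over $U_q(\g_J)$ if and only if the roots at $i$ and $j$ form strings whose centres have ratio $q^{\pm(\lambda_i+\lambda_j+d)}$ \cite{CP96}.

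\item[(c)] The Kirillov--Reshetikhin module of highest weight $k\varpi_i$, $k\geq1$, is simple over $U_q(\g)$ if and only if either $\alpha_i$ has coefficient $1$ in $\theta$, or $k=1$ and $\alpha_i^\vee$ has coefficient $1$ in $\theta^\vee$. This is read off from the decompositions in \cite{HKOTY99}, proved in \cite{Her06,DK08}.

\item[(d)] Let $\g$ be of type $B$ or $C$. Let $\Phi^1$ be the set of positive roots all of whose coefficients are at most $1$. By \cite{Nao13}, every minimal affinization of $V(\lambda)$ has the character of the graded $\g[t]$-module $M(\lambda)$ generated by a vector $v$ of weight $\lambda$, with the relations
\[
\mathfrak n^+[t]v=t\mathfrak h[t]v=t^2\mathfrak n^-[t]v=0,\quad f_i^{\lambda_i+1}v=0,\quad(f_\alpha\otimes t)v=0\ \ (\alpha\in\Phi^1).
\]

\item[(e)] Every summand of $V(\theta)\otimes V(\lambda)$ has highest weight $\lambda+\mu$, where $\mu$ is a root or zero. For a positive root $\beta$, the summand $V(\lambda-\beta)$ occurs if and only if $(\mathrm{ad}\,e_i)^{\lambda_i+1}f_\beta=0$ for all $i$ \cite{PRV67}.
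\end{enumerate}

\begin{lemma}\label{L:factor}
If $V(\lambda)$ has an untwisted extension and $\lambda_i>0$, then $\alpha_i^\vee$ has coefficient $1$ in $\theta^\vee$.
\end{lemma}

\begin{proof}
Embed the extension $L$ in $L_1\otimes\cdots\otimes L_m$ as in (a). Let $v_k\in L_k$ be a highest weight vector and set $V_k=U_q(\g)v_k$. Then
\[
L=U_q(\g)(v_1\otimes\cdots\otimes v_m)\subset V_1\otimes\cdots\otimes V_m .
\]
The $m$ terms of $E_0(v_1\otimes\cdots\otimes v_m)$ lie in different tensor products of weight spaces. Hence $E_0v_k\in V_k$ for each $k$. As $E_0$ commutes with the $F_j$ for $j\neq0$, it preserves $V_k$. The same argument with lowest weight vectors shows that $F_0$ preserves $V_k$. Thus $L_k=V_k$, and (c) applies.
\end{proof}

\begin{proposition}\label{P:untwisted}
The module $V(\lambda)$ has an untwisted extension exactly in the following cases:
\begin{enumerate}
\item $\g$ is of type $A_n$;
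\item $\g$ is of type $B_n$, $\lambda_2=\cdots=\lambda_{n-1}=0$ and $\lambda_n\leq1$;
\item $\g$ is of type $C_n$ and $\lambda_1+\cdots+\lambda_{n-1}\leq1$;
\item $\g$ is of type $D$ or $E$, and $\lambda$ is supported on at most two nodes, each having coefficient $1$ in $\theta$;
\item $(\g,\lambda)$ is $(F_4,\varpi_4)$ or $(G_2,\varpi_1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In type $A$ we use the evaluation homomorphism \cite{Jim86b}. In types $F_4$ and $G_2$, Lemma \ref{L:factor} leaves only multiples of the stated weight. By (b) an extension is then a Kirillov--Reshetikhin module, and (c) gives the result.

\smallskip\noindent\textit{Types $B$ and $C$}. An extension is necessarily a minimal affinization. So one exists if and only if the degree one part of $M(\lambda)$ vanishes. By (d), this part is the quotient of the classical module $\g\otimes V(\lambda)$ by the submodule generated by
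\[
\Big(\mathfrak h\oplus\mathfrak n^+\oplus\bigoplus_{\alpha\in\Phi^1}\g_{-\alpha}\Big)\otimes v .
\]
A nonzero map $\g\otimes V(\lambda)\to V(\lambda+\mu)$ is nonzero on $\g_\mu\otimes v$, since $\g\otimes v$ generates the source under $\mathfrak n^-$. It vanishes on $\g_\nu\otimes v$ unless $\nu\leq\mu$. Hence the quotient is nonzero if and only if $V(\lambda-\beta)$ occurs in $\g\otimes V(\lambda)$ for some positive root $\beta\notin\Phi^1$. We decide this with (e).

In type $B_n$ these roots are $\epsilon_i+\epsilon_j$ with $i<j$. Such a root requires $\lambda_j\geq1$ if $j<n$, and $\lambda_n\geq2$ if $j=n$. For $i=j-1$ there is no other requirement. In type $C_n$ the roots are $\epsilon_i+\epsilon_j$ with $i\leq j<n$. The condition is $\lambda_i\geq2$ if $i=j$, and $\lambda_i,\lambda_j\geq1$ if $i<j$. This gives (2) and (3).

\smallskip\noindent\textit{Types $D$ and $E$}. By Lemma \ref{L:factor}, necessity will follow once we exclude the support $\{1,n-1,n\}$ in type $D_n$. For each of these three nodes, let $m_i$ be $\lambda_i$ plus the distance from $i$ to the trivalent node. Applying (b) to the three paths joining them gives
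\[
\pm(m_1+m_{n-1})\pm(m_{n-1}+m_n)\pm(m_n+m_1)=0
\]
for some choice of signs. This is impossible because the $m_i$ are positive.

Conversely, let $\lambda$ be as in (4), and let $J$ be the smallest connected subdiagram containing its support. By (b), we can choose $L$ so that $L_J$ is simple over $U_q(\g_J)$. Then $L_J$ lies in the top summand $V(\lambda)$ of $L$.

Suppose that $V(\lambda-\beta)$ occurs in $V(\theta)\otimes V(\lambda)$, with $\beta$ positive. By (e), $f_\beta$ is a highest weight vector for the Levi subalgebra whose nodes lie outside the support of $\lambda$. The coefficients of $\beta$ on the support are $0$ or $1$, and they are not all zero. The root spaces with given such coefficients form a simple module of the Levi subalgebra. It follows that $\beta$ is a simple root in the support, or $\beta=\sum_{j\in J}\alpha_j$. Consequently
\[
\Hom_{U_q(\g)}\big(V(\theta)\otimes V(\lambda),\,L/V(\lambda)\big)=0 .
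\]
In the $U_q(\g)$-module $\End(L)$, the operator $F_0$ is a highest weight vector of weight $\theta$, and $E_0K_0^{-1}$ is a lowest weight vector of weight $-\theta$. Each generates a copy of $V(\theta)$. So both preserve $V(\lambda)$, and $L=V(\lambda)$.
\end{proof}

\subsection{Twisted extensions}\label{ssec:twisted}

Suppose that $A$ is of type $X^{(r)}$ with $r=2$ or $3$, and let $\widetilde\g$ be the simple Lie algebra of type $X$. The node $0$ has coefficient $1$ in the primitive imaginary root. So $\g$ is the fixed subalgebra of an outer automorphism of $\widetilde\g$ of order $r$, and the affine Lie algebra is realized by the corresponding twisted loop algebra \cite[Ch.~8]{Kac90}.

The possible pairs are listed below. The last column gives the highest weights of those non-trivial simple $\g$-modules which are restrictions of $\widetilde\g$-modules, as classified by Dynkin \cite{Dyn57}.
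\begin{equation}\label{twisted}
\begin{array}{l|l|l|l}
A&\widetilde\g&\g&\lambda\\\hline
A_{2n}^{(2)}\ (n\geq1)&\mathfrak{sl}_{2n+1}&B_n&\varpi_1,\dots,\varpi_{n-1},\ 2\varpi_n\\
A_{2n-1}^{(2)}\ (n\geq3)&\mathfrak{sl}_{2n}&D_n&\varpi_1,\dots,\varpi_{n-2},\ \varpi_{n-1}+\varpi_n\\
A_{2n-1}^{(2)}\ (n\geq3)&\mathfrak{sl}_{2n}&C_n&k\varpi_1\\
D_{n+1}^{(2)}\ (n\geq2)&\mathfrak{so}_{2n+2}&B_n&k\varpi_n\\
E_6^{(2)}&E_6&C_4&\varpi_2\\
E_6^{(2)}&E_6&F_4&\text{none}\\
D_4^{(3)}&\mathfrak{so}_8&A_2&\varpi_1+\varpi_2\\
D_4^{(3)}&\mathfrak{so}_8&G_2&\text{none}
\end{array}
\end{equation}
Here $B_1=A_1$ and $D_3=A_3$, and each row is read up to diagram automorphisms of $\g$. The $\widetilde\g$-modules involved are exterior powers, symmetric powers, Cartan powers of half-spin modules, and the modules of dimensions $27$ and $8$. The highest weight of each is a multiple of a minuscule weight.

\begin{proposition}\label{P:twisted}
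The module $V(\lambda)$ has an extension of a given twisted type if and only if $\lambda$ appears in the corresponding row of \eqref{twisted}.
\end{proposition}

\begin{proof}
By (c), each $\widetilde\g$-module just mentioned has the character of an untwisted Kirillov--Reshetikhin module. By \cite{Her10}, restricting the character of such a module to the fixed Cartan subalgebra gives the character of a twisted Kirillov--Reshetikhin module. The latter then has the character of $V(\lambda)$, and so it is an extension.

Conversely, suppose that an extension exists. Work over the field of complex Puiseux series in $q-1$, with valuation ring $\mathcal O$. The standard $\mathcal O$-lattice in $V(\lambda)$ reduces to the simple $\g$-module $\overline V$ of highest weight $\lambda$. Choose scalars $a,b$ such that $aE_0$ and $bF_0$ preserve the lattice and have nonzero reductions $e_0$ and $f_0$. By \eqref{EF}, $ab$ lies in $\mathcal O$. If $c$ is its residue, then
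\[
[e_0,f_i]=0=[e_i,f_0]\quad(i\neq0),\qquad[e_0,f_0]=c\,\alpha_0^\vee .
\]

\noindent\textit{Claim}. The residue $c$ is nonzero.

\smallskip\noindent\textit{Proof of claim}. Suppose that $c=0$. The $\g$-submodule of $\End(\overline V)$ generated by $e_0$ is spanned by its iterated commutators with the $e_i$, so it commutes with $f_0$. Let $S$ be the unital algebra generated by this submodule. It is stable under the connected group with Lie algebra $\g$, and hence so are its radical and its central idempotents. Since $\overline V$ is simple, $S$ is a matrix algebra. Therefore $\overline V=V_1\otimes V_2$ as a $\g$-module, with $e_0\in\End(V_1)$ and $f_0\in\End(V_2)$. Both factors are non-trivial, because $\alpha_0\neq0$. But a tensor product of two non-trivial modules of a simple Lie algebra is never simple. This proves the claim.

\smallskip
After rescaling $f_0$, the Chevalley relations for $A$ hold on $\overline V$. The Serre relations follow from $\mathfrak{sl}_2$-theory, and the canonical central element acts by zero. So $\overline V$ is a simple module of the twisted loop algebra of $\widetilde\g$. Every finite-dimensional simple module of this algebra is a tensor product of evaluation modules \cite{NSS12}. Since $\overline V$ is simple over $\g$, there is only one factor. Thus $\overline V$ is the restriction of a $\widetilde\g$-module, and $\lambda$ appears in \eqref{twisted}.
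\end{proof}

The first part of Theorem \ref{T:II} is Proposition \ref{P:Bax}. The table in its second part is the union of the lists in Propositions \ref{P:untwisted} and \ref{P:twisted}.

\end{document}
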